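\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\df}{\mathsf{d}}
\newcommand{\bin}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}

\title[Stable uncomputability of the spectral gap]{Pattern-equivariant chains and stable uncomputability of the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The spectral gap of a translation invariant quantum spin system is undecidable, but the known constructions are finely tuned. We show that uncomputability persists on open sets of interactions. For one fixed local dimension we compute, from a Turing machine, a nearest neighbour Hamiltonian on $\Z^2$ and a ball of translation invariant perturbations around it. Throughout this ball the gap is at least $1/2$, unless the machine halts with output $1$, in which case it is exponentially small in the running time. Among the stably gapped examples it is undecidable whether the ground state is a crystal or a quasicrystal. The obstruction to stability is a class in degree zero pattern-equivariant homology, and we build hierarchical tilings for which this homology is one-dimensional.
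\end{abstract}
\maketitle

\section*{Introduction}

Cubitt, P\'erez-Garc\'ia and Wolf \cite{CPW} proved that no algorithm decides whether a translation invariant nearest neighbour Hamiltonian on $\Z^2$ is gapped, even when the local dimension is fixed. The result has been extended to spin chains \cite{BCLP}. Bausch, Cubitt and Watson \cite{BCW} obtained a one-parameter family whose phase is uncomputable on a set of parameters of positive measure.

These Hamiltonians are finely tuned. In the planar constructions, the outcome of a computation is recorded in a difference of energy densities between competing states. This difference has no computable lower bound, so any fixed uncertainty in the couplings can hide it. The one-parameter family of \cite{BCW} tolerates changes in one chosen direction only. A physical phase, however, is an open set of interactions. This leaves a basic problem (see the survey \cite{PE} for context). \emph{Is uncomputability an artefact of fine tuning? Do the gap and the phase become computable once they are promised to be stable under all small perturbations?} We show that they do not.

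\medskip
\noindent{\bf Theorem \ref{thm:main}} (abridged).
{\sl For a fixed local dimension, one can compute from $n$ a nearest neighbour Hamiltonian on $\Z^2$ and a radius $\epsilon_n>0$ such that every translation invariant perturbation of size at most $\epsilon_n$ behaves as follows. If the $n$th Turing machine runs forever, the system is a quasicrystal with gap at least $1/2$. If it halts with output $0$, the system is a crystal with gap at least $1/2$. If it halts with output $1$ after $T$ steps, the gap is at most $2^{-n-T}$.}
\medskip

The perturbations may be quantum and of infinite range, with exponential decay. To our knowledge this is the first such result on open sets of interactions. We point out two differences from \cite{CPW}. We use the bulk gap of infinite volume ground states, since our systems break translation symmetry. Also, in the third case we bound the gap on the whole ball, and do not claim that it is exactly zero there.

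The main idea comes from Walton's pattern-equivariant (PE) homology \cite{Wal}, which is Poincar\'e dual to the PE cohomology of Kellendonk and Putnam \cite{KP}. Walton considers infinite chains whose coefficients are determined by the local pattern. For hierarchical tilings he computes their homology by pushing chains across supertiles. Now a translation invariant potential is a PE $0$-chain, and adding a PE boundary to it does not change the dynamics. So if the degree zero homology consists only of constants, no potential can prefer one tiling to another. We design a hierarchy whose connecting maps in degree zero eventually have rank one, and which also runs a computation. A Newton iteration then reduces a quantum perturbation to a sequence of PE $0$-chains, each of which is removed by a boundary.

Existing stability theorems do not cover this situation. Quantum Pirogov--Sinai theory \cite{BKU,DFF} requires finitely many periodic ground states. The theorems of \cite{BHM,BH,MZ} require locally indistinguishable ground states, whereas distinct tilings are locally distinguishable. We do follow the strategy of iterated block diagonalisation from \cite{BHM}, with the spectral filters of \cite{HW,BH}, but a homological condition replaces indistinguishability. That condition is a local form of Mi\c{e}kisz's strict boundary condition, which governs the stability of classical ground states \cite{Mie97}; see \cite{Mie26,MT} for recent work on the classical problem. It is also related to Sadun's exact regularity \cite{Sad}. Our tile sets use the fixed point method of G\'acs \cite{Gac} and of Durand, Romashchenko and Shen \cite{DRS}. The masking in Subsection \ref{sub:bal} is in the spirit of the private circuits of \cite{ISW}.

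\subsection*{Organisation of Paper}
In Section \ref{sec:spin} we fix notation, state the main theorem and introduce PE chains. In Section \ref{sec:tiles} we construct the hierarchy of tile sets. In Section \ref{sec:sectors} we show how two on-site fields select the input of the computation, and establish the homological properties of the selected tilings. Quantum perturbations are treated in Section \ref{sec:pert}, whose final subsection proves the theorem.

\section{Spin Systems and PE Chains}\label{sec:spin}

\subsection{Interactions and Gaps}

Let $\mc A$ be a finite set. Place a copy of $\mathbb C^{\mc A}$ at each site of $\Z^2$, and let $\mf A$ be the quasi-local algebra, with translations $\tau_x$. Write $B_r=[-r,r]^2\cap\Z^2$, write $\mf A_r$ for the observables supported in $B_r$, and let $E_r\colon\mf A\to\mf A_r$ be the normalised partial trace. Local functions on $\mc A^{\Z^2}$ are identified with diagonal observables. For $R\ge1$ put
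\[
|a|_R=\max\Big\{\|a\|,\ \sup_{r\ge0}e^{r/R}\|a-E_ra\|\Big\}.
\]
We call $a$ \emph{localised} if some $|a|_R$ is finite. An \emph{interaction} is a localised self-adjoint element $v$. It stands for the Hamiltonian $\sum_x\tau_xv$ and defines the derivation $\delta_v(a)=i\sum_x[\tau_xv,a]$. Approximating both factors within radius less than $|x|/2$ gives
\begin{equation}\label{eq:der}
\|\delta_v(a)\|\le CR^2|v|_R|a|_R .
\end{equation}

\begin{definition}
A state $\omega$ \emph{has gap $\gamma\geq 0$} for $v$ if, for all local $a$,
\begin{equation}\label{eq:gap}
-i\,\omega(a^*\delta_v(a))\ \ge\ \gamma\Var_\omega(a),\qquad \Var_\omega(a)=\omega(a^*a)-|\omega(a)|^2 .
\end{equation}
It is a \emph{ground state} if this holds with $\gamma=0$, and is \emph{gapped} if it holds with some $\gamma>0$. We let $\gamma(v)$ be the supremum of the gaps of all ground states.
\end{definition}

This is the usual bulk gap \cite{Tas}: for $\gamma>0$, the GNS Hamiltonian has one-dimensional kernel and no spectrum in $(0,\gamma)$. By \eqref{eq:der}, inequality \eqref{eq:gap} extends to localised $a$. Suppose that an automorphism $\alpha$ commutes with translations, and that $\alpha^{\pm1}$ preserve localised elements. Then $\alpha\delta_v=\delta_{\alpha(v)}\alpha$, so $\omega$ has gap $\gamma$ for $v$ if and only if $\omega\circ\alpha^{-1}$ has gap $\gamma$ for $\alpha(v)$.

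We use the Lieb--Robinson bound \cite{LR} in the form given in \cite{Has}. Let a finite range Hamiltonian have terms $\Phi_Z$ supported on sets $Z$, and derivation $\delta$. Suppose that $\sum_{Z\ni x}|Z|e^{\operatorname{diam}(Z)/R}\|\Phi_Z\|\le J$ for every $x$. Then for $a\in\mf A_s$ and $r\ge s$,
\begin{equation}\label{eq:LR}
\|(1-E_r)e^{t\delta}(a)\|\le 2|B_s|\,\|a\|\,e^{2J|t|-(r-s)/R}.
\end{equation}
This is the usual commutator bound, averaged over unitaries supported outside $B_r$.

\subsection{The Main Theorem}

Fix a standard enumeration of Turing machines by $n\ge1$. Each is run on the empty tape, and if it halts then it does so after $T\ge1$ steps with output $0$ or $1$.

\begin{theorem}\label{thm:main}
There are a finite set $\mc A$, an integer valued diagonal nearest neighbour interaction $\df$, and diagonal on-site projections $\mathsf m_1,\mathsf m_2$ with the following property. From $n$ one can compute rationals $\lambda_n,\lambda_n'$ and $\epsilon_n>0$ such that, for every self-adjoint $v$ with $|v|_1\le\epsilon_n$, the interaction
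\[
H=\df-\lambda_n\mathsf m_1+\lambda'_n\mathsf m_2+v
\]
satisfies:
\begin{enumerate}
\item[(i)] If machine $n$ does not halt, then $H$ has a ground state with gap $1/2$, and no gapped ground state has a non-zero period.
\item[(ii)] If it halts with output $0$, then $H$ has a ground state with gap $1/2$ which is invariant under a finite index subgroup of $\Z^2$.
\item[(iii)] If it halts with output $1$ after $T$ steps, then $\gamma(H)\le2^{-n-T}$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Fix this local dimension. Consider algorithms whose input is a rational nearest neighbour interaction $H_0$ and a rational $\epsilon>0$, and let $U=\{H:|H-H_0|_1\le\epsilon\}$.
\begin{enumerate}
\item[(a)] No algorithm always returns a number within $1/10$ of $\gamma(H)$ for some $H\in U$.
\item[(b)] No algorithm decides whether $H_0$ has a periodic gapped ground state, even given the promise that $\gamma\ge1/2$ on $U$ and that the answer is constant on $U$.
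\end{enumerate}
\end{corollary}

\begin{proof}
An algorithm for (a) would decide whether machine $n$ halts with output $1$, since $2^{-n-T}\le1/4$. An algorithm for (b), applied to machines modified so as never to output $1$, would decide whether they halt.
\end{proof}

\subsection{PE Chains}

A local function $\varphi$ assigns to each configuration the infinite $0$-chain with coefficient $\tau_x\varphi$ at the site $x$. A pair of local functions similarly assigns a $1$-chain on the edges of $\Z^2$. On tilings these are the PE chains of \cite{Wal}. The boundaries of such $1$-chains are exactly the finite sums of functions $\tau_x\psi-\psi$ with $\psi$ local.

We shall need these relations on all configurations, and for non-diagonal observables. Write $a\sim b$ if $a-b$ is a scalar plus a finite sum of terms $\tau_x\psi-\psi$ with $\psi$ local. Then $\delta_a=\delta_b$.

\begin{exmp}
For the Ising ferromagnet, the degree zero PE homology of the space of ground configurations is $\R^2$. The spin at the origin is not homologous to a constant, and an arbitrarily weak field selects one phase. For the antiferromagnet the homology is $\R$: a local function has the same sum over every $2\times2$ block of either chequerboard. We shall imitate the antiferromagnet at every scale.
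\end{exmp}

The next lemma is our version of pushing a $0$-chain across supertiles.

\begin{lemma}\label{lem:av}
Suppose that a translation invariant local rule selects, in every configuration, a family of disjoint squares of bounded size. Let $\varphi$ be a local function. Define $\bar\varphi$ as the mean of $\tau_x\varphi$ over the selected square containing the origin, and as $\varphi$ if there is no such square. Then $\varphi\sim\bar\varphi$.
\end{lemma}

\begin{proof}
Let $\psi_x=\varphi/|Q|$ if $0$ and $x$ lie in a common selected square $Q$, and $\psi_x=0$ otherwise. These are local functions, and only finitely many are non-zero. We have $\bar\varphi-\varphi=\sum_x(\tau_{-x}\psi_x-\psi_x)$.
\end{proof}

\section{A Hierarchy of Tile Sets}\label{sec:tiles}

\subsection{Simulations}

Let $\mc C=\mathbb F_2^\ell$. A \emph{tile set} is a subset of $\mc C^5$. The entries of a tile are its west, east, south and north colours, and a decoration, which is zero unless stated otherwise. A pattern is \emph{valid} if adjacent tiles have the same colour on their common edge. A \emph{marking} is a map $\mu$ from the tiles to $\{0,1,2\}$, and $t$ is \emph{marked} if $\mu(t)\ne0$.

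\begin{definition}
A tile set $\mc S$ \emph{simulates} $\mc R$ with \emph{zoom} $M$ if the following hold. Each tile of $\mc S$ has an \emph{address} in $(\Z/M)^2$, and matching neighbours have consecutive addresses. There is a bijection $\sigma$ from $\mc R$ to the valid $M\times M$ blocks with address $(0,0)$ at the lower left. Two blocks $\sigma(t),\sigma(t')$ match along a side exactly when $t,t'$ do.
\end{definition}

\subsection{Balancing}\label{sub:bal}

\begin{lemma}\label{lem:bal}
Let $\mc R\subseteq\mc C^5$ have a marking $\mu$, and put $q=2^{7\ell}$. There is a tile set $\mf B(\mc R)$ with a marking, related to $\mc R$ by two successive simulations of zooms $2q$ and $4$, whose composite $\sigma$ satisfies:
\begin{enumerate}
\item[(a)] The number of copies of each tile in $\sigma(t)$ depends only on $\mu(t)$.
\item[(b)] If $t$ is marked, then $\sigma(t)$ has exactly one marked tile, of mark $\mu(t)$. Otherwise it has none.
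\item[(c)] Each aligned $4\times4$ block of $\sigma(t)$ determines $t$.
\item[(d)] Colours have at most $21\ell+20$ bits. Membership and marks can be computed in time polynomial in $\ell$, with one query about $\mc R$ and $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{First simulation.} Let $G=\mc C^5\times\mc C\times\mc C$, so $|G|=q$. Let $\bin i\in G$ be the binary expansion of $i$ modulo $q$. An address $(i,j)\in\{0,\dots,2q-1\}^2$, read modulo $2q$, lies in the \emph{quadrant} $p=(\lfloor i/q\rfloor,\lfloor j/q\rfloor)$. For $t\in\mc R$ put $c_p(t)=(t,x,y)$. Here $x$ is the west colour of $t$ if $p_1=0$ and the east colour otherwise, and $y$ is the south colour if $p_2=0$ and the north colour otherwise. Define linear maps $\pi_i,\pi_j'$ of $G$ to be the identity, except that
\begin{align*}
\pi_{q-1}(t,x,y)&=(t,0,y),&\pi_{2q-1}(t,x,y)&=(0,x,0),\\
\pi'_{q-1}(t,x,y)&=(t,x,0),&\pi'_{2q-1}(t,x,y)&=(0,0,y).
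\end{align*}
The tiles of $\mc R'$ are the triples $(i,j,\xi)$ with $\xi\in G$, subject to $\xi\in c_p(\mc R)$ whenever $\bin i=\bin j$. Their colours, which determine them, are
\begin{align*}
\text{east: }&(i,j,\pi_i\xi),&\text{west: }&\big(i-1,j,\pi_{i-1}(\xi+\bin i+\bin{i-1})\big),\\
\text{north: }&(i,j,\pi'_j\xi),&\text{south: }&\big(i,j-1,\pi'_{j-1}(\xi+\bin j+\bin{j-1})\big).
\end{align*}
Put $\zeta=\xi+\bin i+\bin j$. Tiles at addresses $(i,j)$ and $(i+1,j)$ match exactly when their values of $\zeta$ agree under $\pi_i$, and similarly in the vertical direction. In a valid block, therefore, $\zeta$ is constant on each quadrant. It lies in $c_p(\mc R)$, because each quadrant has a site with $\bin i=\bin j$. The four quadrants share the same $t$. So the valid blocks are exactly those given by
\begin{equation}\label{eq:mask}
\xi=c_p(t)+\bin i+\bin j\qquad(t\in\mc R).
\end{equation}
Two such blocks match when the corresponding colours of their tiles $t$ agree. Hence $\mc R'$ simulates $\mc R$, and any single tile of the block determines $t$.

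\emph{Second simulation.} We spread a tile of $\mc R'$ over $16$ cells, so that no cell sees $i$, $j$ and $\xi$ together. Let $\chi_p(\xi)=\mu(t)$ if $\xi=c_p(t)$ with $t\in\mc R$, and $\chi_p(\xi)=*$ otherwise. Let $\eta(i,j)$ be $2$ at $(0,0)$, be $1$ at the other addresses with $\bin i=\bin j$, and be $0$ elsewhere. A tile of $\mf B(\mc R)$ consists of an address in $(\Z/4)^2$, a quadrant $p$, and values of the variables listed at that address:
\[
\begin{array}{c|c|c|c|c|}
 &0&1&2&3\\\hline
3& &j,\xi,\chi&j,\chi,\eta&i\\\hline
2& &i,\xi&i,j,\eta&i\\\hline
1&i,\xi&i,\xi&j,\xi&i,\xi\\\hline
0&j&j,\xi&j&i,j\\\hline
\end{array}
\]
Addresses are written (column, row). We impose three conditions. At $(1,3)$ we require $\chi=\chi_p(\xi)$. At $(2,2)$ we require that $p$ is the quadrant of $(i,j)$ and that $\eta=\eta(i,j)$. At $(2,3)$ we require $\chi\ne*$ if $\eta\ne0$.

Every edge colour records the position of the edge modulo $4$. An edge inside the block also records $p$ and all variables common to its two cells. On the boundary of the block, the following further data are recorded:
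\begin{itemize}
\item row $1$ shows $(i,\pi_i\xi)$ to the east and $(i-1,\pi_{i-1}(\xi+\bin i+\bin{i-1}))$ to the west;
\item column $1$ shows $(j,\pi'_j\xi)$ to the north and $(j-1,\pi'_{j-1}(\xi+\bin j+\bin{j-1}))$ to the south;
\item row $0$ shows $j$ at both ends, and column $3$ shows $i$ at both ends.
\end{itemize}
The cells holding any one variable form a connected set with at least two elements. So tiles are determined by their colours, and valid blocks correspond to tiles of $\mc R'$, with the same matching relation. Give a tile the mark $\chi$ if it is at $(2,3)$ and has $\eta=2$, and the mark $0$ otherwise. Properties (b), (c) and (d) are now immediate.

For (a), fix a quadrant and a cell of the table. A cell holding neither $\xi$ nor $\chi$ does not depend on $t$. A cell holding $\xi$ holds only one of $i,j$. Fix that coordinate and let the other run through its $q$ values. By \eqref{eq:mask}, $\xi$ then runs once through $G$, whatever $t$ is. The remaining cell is $(2,3)$. For fixed $j$, the same argument shows that the multiset of values of $\chi$ is independent of $t$. Exactly one value of $i$ gives $\eta\ne0$, and there $\chi=\mu(t)$. So the counts depend only on $\mu(t)$.
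\end{proof}

\subsection{The Hierarchy}

Put $K(n)=n+T$ if machine $n$ halts after $T$ steps, and $K(n)=\infty$ otherwise.

\begin{proposition}\label{prop:hier}
There are constants $s_0,c_0$ and non-empty tile sets $\mc A_k$ $(k\ge0)$ and $\mc A_k^n$ $(1\le n\le k\le K(n))$ with markings, whose colours have $\ell_k=2(s_0+k)+c_0$ bits, such that:
\begin{enumerate}
\item[(a)] With zoom $M_k=2^{s_0+k}$, the set $\mc A_k$ simulates $\mf B(\mc A_{k+1}\cup\mc A_{k+1}^{k+1})$, and $\mc A_k^n$ simulates $\mf B(\mc A^n_{k+1})$ for $k<K(n)$. The sets $\mc A_k$ and $\mc A_k^k$ share no colour.
\item[(b)] For these simulations, the central tile of a valid $3\times3$ pattern determines the ring of tiles surrounding its image.
\item[(c)] A block of $\mc A_k$ has exactly one marked tile, with the mark of the tile it simulates, if that tile is marked; otherwise it has none. Tiles of $\mc A_n^n$ have mark $2$ at address $(0,0)$ and mark $1$ elsewhere. Tiles of $\mc A_k^n$ are unmarked for $k>n$.
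\item[(d)] If machine $n$ halts, all edges of all tiles of $\mc A^n_{K(n)}$ have the same colour. There is one such tile if the output is $0$. There are two, with different decorations, if the output is $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the layout of \cite[Sections 2.2, 2.3 and 5]{DRS}. Fix a deterministic universal Turing machine with polynomial overhead, and a tile set for its space-time diagrams. For a word $w$ and integers $0\le n\le k\le s$, with $s$ large compared with $|w|$, define a tile set $\mc U(w,s,k,n)$ as follows.

Colours record addresses modulo $2^s$, a flag saying whether $n>0$, and a payload from a fixed alphabet. So they have $2s+c_0$ bits for a constant $c_0$. From the middle of each side of a block run $100s$ wires, each carrying one bit. They have boundedly many bends, may cross, and end on the bottom row of a central square of side $2^{s-3}$. The rest of that row is fixed: it holds $w$ as a program, followed by the input $(w,s,k,n)$, with the integers in unary. The square holds the resulting space-time diagram. Its top row must be accepting, and one designated tile there displays an output in $\{0,1,2\}$. All unused payloads are blank. The outer ring of the block contains only blank tiles and wires perpendicular to the side, and its corners are blank.

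The role of an address in this layout, and hence membership in $\mc U(w,s,k,n)$, is computable in time polynomial in $|w|+s$. This does not involve running $w$. If $n=0$, mark the designated tile with the output it displays and leave the other tiles unmarked. If $n>0$, mark the tiles as in (c).

Now let $w_0$ be a program which, given $(w,s,k,n)$ and four strings of $100s$ bits, does the following. If $n=0$ it sets
\[
\mc R=\mc U(w,s+1,k+1,0)\cup\mc U(w,s+1,k+1,k+1).
\]
If $n>0$ it runs machine $n$ for $k+1-n$ steps. If that machine halts at the last of these steps, $\mc R$ is the unmarked set described in (d). Otherwise $\mc R=\mc U(w,s+1,k+1,n)$. The program accepts exactly when the four strings are the padded colours of a tile of $\mf B(\mc R)$, and it outputs the mark of that tile. By Lemma \ref{lem:bal}(d), its running time is polynomial in $|w|+s$.

Take $w=w_0$. Choose $s_0$ so that for all $s\ge s_0$ the colours fit on the wires, and every such computation fits in the central square. Put $\mc A_k=\mc U(w_0,s_0+k,k,0)$, and $\mc A_k^n=\mc U(w_0,s_0+k,k,n)$ for $k<K(n)$. Define $\mc A^n_{K(n)}$ by (d). A valid block is determined by the bits on its wires, and exists exactly when $w_0$ accepts them. This gives (a) and (c). The form of the outer ring gives (b).
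\end{proof}

From now on $\mc A=\mc A_0$. Let $\df$ count the mismatches on the east and north edges of the origin, and let $\mathsf m_i$ indicate that the tile at the origin has mark $i$.

Composing simulations turns a tile of $\mc A_k$ or $\mc A_k^n$ into a square pattern over $\mc A$, which we call a \emph{level $k$ supertile}. In the second case it \emph{belongs to sector $n$}. Its side $L_k$ depends only on $k$. Since $\log(L_{k+1}/L_k)$ is an increasing affine function of $k$,
\begin{equation}\label{eq:growth}
L_{k+1}\ge2L_k,\qquad L_{k+2}\le CL_k^{11/10}.
\end{equation}

We record two consequences of the definition of a simulation, each obtained by induction through the successive simulations.

First, two supertiles occurring in any configuration are nested or disjoint, and a supertile determines the tile it came from. Indeed, overlapping blocks have the same position, by their addresses.

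Second, a valid rectangle with sides at least $2L_k$ can be \emph{decoded} up to level $k$, unless the process ends earlier at level $K(n)$ of some sector $n$. That is, for some translate of the grid $L_k\Z^2$, the cells contained in the rectangle are supertiles and they form a valid pattern. This pattern lies over a single one of the sets $\mc A_k$, $\mc A_k^n$, because $\mc A_j$ and $\mc A_j^j$ share no colour.

\section{PE Homology of the Sectors}\label{sec:sectors}

Fix $n$, and write $K=K(n)$. From now on $C$ denotes positive constants that can be computed from $n$. In particular they do not depend on whether, or when, the machine halts.

\subsection{Selecting a Sector}

Put $r_0=2L_{n+1}+1$ and define
\[
u=(M_n^2/2-1)\mathsf m_2-\mathsf m_1,\qquad
\lambda_n=\big(8M_n^2|B_{r_0-1}|\big)^{-1},\qquad \lambda_n'=\lambda_n(M_n^2/2-1).
\]
So the unperturbed interaction of Theorem \ref{thm:main} is $\df+\lambda_nu$.

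\begin{lemma}\label{lem:h}
We have $\df+\lambda_nu\sim h$ for a function $h\in\mf A_{r_0}$ with $\frac34\df\le h\le C$. It vanishes exactly when $\tau_x\df=0$ for all $x\in B_{r_0-1}$ and the origin lies in a level $n+1$ supertile of sector $n$. Its non-zero values are at least $c=\lambda_nL_n^{-2}/4$.
\end{lemma}

\begin{proof}
Select the level $j+1$ supertiles of sector $j$ for $1\le j\le n$, together with the supertiles coming from $\mc A_{n+1}\cup\mc A_{n+1}^{n+1}$. No selected square contains another, so they are disjoint. If $\tau_x\df=0$ throughout $B_{r_0-1}$, decoding shows that the origin lies in one of them.

By Lemma \ref{lem:bal}(b) and Proposition \ref{prop:hier}(c), a supertile coming from $t\in\mc A_j\cup\mc A_j^j$ has one marked site, of mark $\mu(t)$, if $t$ is marked, and none otherwise. The mean of $u$ over a level $j+1$ supertile of sector $j$ is therefore
\[
L_j^{-2}\Big(\frac{M_n^2}{2M_j^2}-1\Big).
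\]
This is positive for $j<n$ and equals $-L_n^{-2}/2$ for $j=n$. Over the other selected squares the mean is at least $-L_{n+1}^{-2}\ge-L_n^{-2}/4$.

Let $\bar u$ be given by Lemma \ref{lem:av}, and let $\bar\df$ be the mean of $\tau_x\df$ over $B_{r_0-1}$. Put
\[
h=\tfrac34\df+\tfrac14\bar\df+\lambda_n\big(\bar u+L_n^{-2}/2\big)\ \sim\ \df+\lambda_nu .
\]
If $\bar\df=0$, the computed means give the claims. If $\bar\df\ne0$, the second term is at least $1/(4|B_{r_0-1}|)$, and the third has at most half that absolute value.
\end{proof}

For $r\ge r_0$, call a pattern on $B_r$ \emph{legal} if $\tau_xh$ vanishes on it whenever $x+B_{r_0}\subseteq B_r$. Let $P_r\in\mf A_r$ be the projection onto the legal patterns. Then
\begin{equation}\label{eq:P}
1-P_r\le c^{-1}\sum_{x+B_{r_0}\subseteq B_r}\tau_xh .
\end{equation}
There is a \emph{legal tiling}, meaning a configuration on which every $\tau_xh$ vanishes. If $K=\infty$, take a limit of centred supertiles of sector $n$. If $K<\infty$, repeat one level $K$ supertile periodically.

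\subsection{Homological Triviality and Rigidity}

Call $r\ge1$ \emph{admissible} unless machine $n$ halts with output $1$ and $r>L_{K-1}$.

\begin{proposition}\label{prop:HR}
There is a function $\theta(r)=Cr^{11/10}$ such that for every admissible $r$:
\begin{enumerate}
\item[(H)] For each real function $\varphi\in\mf A_r$ there is a real function $\varphi^\circ\in\mf A_{\theta(r)}$ with
\[
\varphi\sim\varphi^\circ,\qquad \|\varphi^\circ\|\le2\|\varphi\|,\qquad\varphi^\circ P_{\theta(r)}=0.
\]
\item[(R)] Two legal patterns on $B_{\theta(r)}$ which agree outside $B_r$ are equal.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k\ge n$ be least with $L_k\ge r$, and suppose first that $k<K$. By \eqref{eq:growth} we may arrange that $\theta(r)\ge10L_{k+1}+r_0$. A legal pattern on $B_{\theta(r)}$ then decodes, on $B_{10L_{k+1}}$, into level $k+1$ supertiles of sector $n$.

For (H), select those level $k+1$ supertiles of sector $n$ which have no mismatch within distance $2L_{k+1}$. Let $Q$ be one of them, coming from $t\in\mc A^n_{k+1}$. It is the centre of a valid $3\times3$ pattern of supertiles. It is also a union of squares $Q_b$, one for each tile $b$ of the block $\sigma(t)$ of Lemma \ref{lem:bal}. By Proposition \ref{prop:hier}(b), the tile $b$ determines the configuration within distance $L_k\ge r$ of $Q_b$. So $\sum_{x\in Q_b}\tau_x\varphi$ depends only on $b$. As $t$ is unmarked, Lemma \ref{lem:bal}(a) shows that the mean of $\varphi$ over $Q$ is a constant $\kappa$, independent of $t$ and of the surroundings. Take $\varphi^\circ=\bar\varphi-\kappa$, with $\bar\varphi$ as in Lemma \ref{lem:av}. It is supported in $B_{4L_{k+1}}$. It vanishes whenever the origin lies in a selected square, and hence on legal patterns.

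For (R), the two patterns share a level $k+1$ supertile outside $B_r$, so their grids agree. Consider a cell of this grid meeting $B_r$. It is divided into $2q\times2q$ squares, the images of the aligned $4\times4$ blocks in Lemma \ref{lem:bal}(c). Each has side $4M_kL_k>2r+1$, so at most four meet $B_r$. Any of the others determines the whole supertile, which is therefore the same in both patterns.

It remains to treat $k\ge K$. Then $r>L_{K-1}$, so the output is $0$ and there is just one level $K$ supertile in sector $n$. Arrange that $\theta(r)\ge r+10L_K+r_0$. A legal pattern is then $L_K\Z^2$-periodic on $B_{r+8L_K}$, which gives (R). For (H), select the level $K$ supertiles of sector $n$ with no mismatch within distance $r+2L_K$, and argue as before.
\end{proof}

When every $r$ is admissible, (H) says that the degree zero PE homology of the space of legal tilings, over $\R$, is spanned by the constants. It also bounds the radius of the $1$-chains which witness this.

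\section{Quantum Perturbations}\label{sec:pert}

\subsection{A Normal Form}

Let $R_0$ be an integer, large enough for the estimates of this section. Each requirement on it compares explicit functions of $R_0$ with constants $C$, so it can be computed from $n$. Put
\[
R_{m+1}=R_m^{5/4},\qquad \varepsilon_m=R_m^{-100},\qquad \varrho_m=\lceil400R_m\log R_m\rceil .
\]
The radius in Theorem \ref{thm:main} is $\epsilon_n=R_0^{-100}$. Fix $v$ with $|v|_1\le\epsilon_n$, and let $H=\df+\lambda_nu+v\sim h+v$.

\begin{proposition}\label{prop:KAM}
Suppose that $\varrho_i$ is admissible for all $i<m$. Then there is an automorphism $\alpha_m$, commuting with translations, such that $\alpha_m^{\pm1}$ preserve localised elements and $\alpha_m\delta_H=\delta_{h_m+v_m}\alpha_m$. Here $h_m=h+\sum_{i<m}w_i$, the elements $w_i,v_m$ are self-adjoint, and
\[
w_i\in\mf A_{R_{i+1}},\qquad w_iP_{R_{i+1}}=0,\qquad\|w_i\|\le C\varepsilon_i,\qquad|v_m|_{R_m}\le\varepsilon_m .
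\]
Moreover $|\alpha_m(a)|_{R_m}\le R_m^{16}|a|_{R_0}$ for all $a$ with $|a|_{R_0}<\infty$.
\end{proposition}

We first note a consequence of this form of $h_m$. Its \emph{terms} are the $\tau_xh$ and $\tau_xw_i$, regarded as supported on the corresponding translates of $B_{r_0}$ and $B_{R_{i+1}}$. Let $H_\rho$ be the sum of the terms supported in $B_\rho$. All of them annihilate $P_\rho$. We have $\pm w_i\le\|w_i\|(1-P_{R_{i+1}})$, and $\sum_i\|w_i\||B_{R_{i+1}}|\le c/4$ for large $R_0$. So \eqref{eq:P} gives
\begin{equation}\label{eq:rel}
H_\rho P_\rho=0,\qquad H_\rho\ \ge\ \tfrac34\sum_{x+B_{r_0}\subseteq B_\rho}\tau_xh\ \ge\ \tfrac34c\,(1-P_\rho).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:KAM}]
Start with $\alpha_0=\mathrm{id}$ and $v_0=v$. Suppose that stage $m$ has been reached and that $r=\varrho_m$ is admissible. Write $R=R_m$, $\varepsilon=\varepsilon_m$ and $\rho=R^{6/5}$. For large $R_0$ we have $\theta(r)\le\rho$ and $r+2R\le\rho/2$. Put $y=E_rv_m$, and let $\delta=i[H_\rho,\cdot\,]$.

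\emph{Step 1: filtering.} Fix a real even Schwartz function $f$ such that $\int f(t)e^{itE}\,dt$ equals $1$ at $E=0$ and vanishes for $|E|\ge c/2$. We obtain it by rescaling one fixed function, so its bounds are computable. Let $F(t)=\int_t^\infty f$ for $t>0$, extended as an odd function. Define self-adjoint elements of $\mf A_\rho$ by
\[
y'=\int f(t)e^{t\delta}(y)\,dt,\qquad g=\int F(t)e^{t\delta}(y)\,dt .
\]
Both have norm at most $C\varepsilon$. Integration by parts gives $\delta(g)=y'-y$. By \eqref{eq:rel},
\[
y'P_\rho=\int f(t)e^{itH_\rho}\,dt\ yP_\rho=P_\rho yP_\rho .
\]

\emph{Step 2: removing the PE $0$-chain.} Let $\varphi\in\mf A_r$ be the diagonal part of $y$. The operator $y$ only connects patterns which agree outside $B_r$. So (R) gives $P_\rho yP_\rho=\varphi P_\rho$. With $\varphi^\circ$ from (H), put
\[
w_m=y'-\varphi+\varphi^\circ .
\]
Then $w_m\sim y'$, $w_m\in\mf A_\rho$, $w_mP_\rho=0$ and $\|w_m\|\le C\varepsilon$. Since $\rho\le R_{m+1}$, this is of the required form. The constant in the norm bound does not depend on $m$.

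\emph{Step 3: conjugating.} Let $\beta=e^{-\delta_g}$ and $\alpha_{m+1}=\beta\alpha_m$. Translating each commutator shows that
\[
-\delta_g(h_m)=i\sum_x[h_m,\tau_xg]\ \sim\ i\sum_x[\tau_{-x}h_m,g]=\delta_{h_m}(g).
\]
By Taylor's formula and Step 1, $\beta(h_m+v_m)\sim h_m+y'+v_{m+1}\sim h_{m+1}+v_{m+1}$, where
\begin{equation}\label{eq:rem}
v_{m+1}=\int_0^1(1-t)e^{-t\delta_g}\delta_g^2(h_m)\,dt+\big(\beta(y)-y\big)+\beta(v_m-y)+(\delta_{h_m}-\delta)(g).
\end{equation}

\emph{Step 4: estimates.} Apply \eqref{eq:LR} to the interaction $g$ with length scale $\rho$. We may take $J=1$, because $C\rho^4\varepsilon\le1$. For $b\in\mf A_s$, $s\ge1$ and $|t|\le1$ this gives
\begin{equation}\label{eq:beta}
|e^{t\delta_g}(b)|_\rho\le Cs^2e^{s/\rho}\|b\| .
\end{equation}
The same holds with any larger length scale, so $\beta^{\pm1}$ preserve localised elements. We bound the four terms of \eqref{eq:rem} in the norm $|\cdot|_\rho$.

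The element $\delta_g^2(h_m)$ lies in $\mf A_{5\rho}$ and has norm at most $C\rho^4\varepsilon^2$. So the first term is at most $C\rho^6\varepsilon^2$. The second is $-\int_0^1e^{-t\delta_g}\delta_g(y)\,dt$, and is at most $C\rho^4\varepsilon^2$ in the same way.

For the third, write $v_m-y=\sum_{s>r}(E_s-E_{s-1})v_m$. The summands have norm at most $C\varepsilon e^{-s/R}$. As $\rho\ge2R$, \eqref{eq:beta} gives the bound
\[
C\varepsilon\sum_{s>r}s^2e^{-s/2R}\le C\varepsilon R^3e^{-r/4R}\le CR^3\varepsilon^2 .
\]

The fourth term is a sum of commutators of $g$ with those terms of $h_m$ which meet $B_\rho$ but are not contained in it. These have total norm at most $C\rho^2$, and lie in $B_{2\rho}\setminus B_{\rho-2R}$. So it is at most $C\rho^2\|(1-E_{\rho-2R})g\|$. Apply \eqref{eq:LR} to $H_\rho$ with length scale $R$. The constant $J$ can be chosen independently of $m$, because $\sum_iR_{i+1}^4\varepsilon_i\le C$. Splitting the integral defining $g$ at $|t|=R^{1/5}/(8J)$, we find
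\[
\|(1-E_{\rho-2R})g\|\le C\varepsilon\Big(r^2e^{-R^{1/5}/4}+\int_{|t|>R^{1/5}/(8J)}|F(t)|\,dt\Big)\le C\varepsilon^2,
\]
since $F$ decays faster than every power.

Altogether $|v_{m+1}|_{R_{m+1}}\le|v_{m+1}|_\rho\le C\rho^6\varepsilon^2\le R^{-125}=\varepsilon_{m+1}$.

Finally, decomposing any $a$ as we did for the third term gives $|\beta(a)|_{R_{m+1}}\le CR^3|a|_R\le R^4|a|_R$. The last assertion follows from $\prod_{i<m}R_i^4\le R_m^{16}$.
\end{proof}

\subsection{Soft Observables}

An observable which preserves legality costs almost no energy. In a gapped state it must therefore have small variance. For a configuration $z$, let $\omega_z$ be the corresponding product state.

\begin{lemma}\label{lem:soft}
Suppose that stage $m$ of Proposition \ref{prop:KAM} is reached, and put $s=R_m^2$. Let $\omega$ be a ground state of $H$ with gap $\gamma\ge0$. Then some translate $\omega'$ of $\omega\circ\alpha_m^{-1}$ satisfies
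\[
\omega'(1-P_{3s})\le R_m^{-40}\qquad\text{and}\qquad\gamma\Var_{\omega'}(b)\le R_m^{-40}
\]
for every $b\in\mf A_s$ which has $\|b\|\le1$ and commutes with $P_{3s}$.
\end{lemma}

\begin{proof}
The state $\nu=\omega\circ\alpha_m^{-1}$ has gap $\gamma$ for $h_m+v_m$. Let $z$ be a legal tiling and let $N$ be large. Sum the ground state inequality over the operators $a=|z_{B_N}\rangle\langle z'|$, where $z'$ runs through the patterns on $B_N$. These are the Kraus operators which reset $B_N$ to $z$, so
\[
\sum_{x\in B_N}\nu\big(\tau_x(h_m+v_m)\big)\le\sum_{x\in B_N}\omega_z\big(\tau_x(h_m+v_m)\big)+O(N),
\]
with $m$ fixed. Now $\omega_z(\tau_xh_m)=0$ and $\|v_m\|\le\varepsilon_m$. By \eqref{eq:rel},
\[
\sum_{x\in B_N}\nu(\tau_xh)\le\tfrac83\varepsilon_m|B_N|+O(N).
\]
Hence some translate $\omega'$ of $\nu$ has $\sum_{x\in B_{3s}}\omega'(\tau_xh)\le3\varepsilon_m|B_{3s}|$. By \eqref{eq:P}, $\omega'(1-P_{3s})\le Cs^2\varepsilon_m$. This gives the first bound.

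Every term of $h_m$ meeting $B_s$ is supported in $B_{3s}$, and so annihilates $P_{3s}$. As $b$ commutes with $P_{3s}$, we get $\delta_{h_m}(b)P_{3s}=0$. Also $\|\delta_{h_m}(b)\|\le Cs^2$, and $\|\delta_{v_m}(b)\|\le Cs^2\varepsilon_m$ by \eqref{eq:der} at length scale $s$. By \eqref{eq:gap} and the Cauchy--Schwarz inequality,
\[
\gamma\Var_{\omega'}(b)\le Cs^2\,\omega'(1-P_{3s})^{1/2}+Cs^2\varepsilon_m\le Cs^3\varepsilon_m^{1/2}=CR_m^{-44}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{The gap in cases (i) and (ii).} Every radius is admissible, so every stage $m$ is reached. Let $z$ be a legal tiling, chosen periodic in case (ii).

Any configuration $z'\ne z$ which agrees with $z$ outside a finite set has a mismatch. Otherwise $z'$ would decode into sector $n$, as it does far from the origin. It would then be legal, contradicting (R). Since $h\ge\frac34\df$, it follows that $\sum_x\tau_xh\ge\frac34$ on every such $z'$. For local $b$ and large $\rho$, \eqref{eq:rel} now gives
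\[
-i\,\omega_z(b^*\delta_{h_m}(b))=\omega_z(b^*H_\rho b)\ge\tfrac9{16}\Var_{\omega_z}(b).
\]
The inequality between the outer expressions extends to localised $b$.

Put $\omega_m=\omega_z\circ\alpha_m$, let $a$ be local, and take $b=\alpha_m(a)$. By Proposition \ref{prop:KAM} and \eqref{eq:der},
\[
\operatorname{Re}\big(-i\,\omega_m(a^*\delta_H(a))\big)\ge\tfrac9{16}\Var_{\omega_m}(a)-CR_m^{18}\varepsilon_m|a|_{R_0}^2 ,
\]
and the imaginary part is bounded by the same error term. The error tends to zero. So every weak$^*$ limit point of $(\omega_m)$ is a ground state of $H$ with gap $1/2$. Each $\alpha_m$ commutes with translations, so the limit has every period of $z$. This proves (ii) and the first assertion of (i).

\emph{Aperiodicity in case (i).} Suppose that a ground state with gap $\gamma>0$ has a period $x\ne0$. Fix $k>n$ with $x\notin L_k\Z^2$. For $p\in\Z^2/L_k\Z^2$, let $b_p$ indicate that the origin lies in a level $k$ supertile whose lower left corner is congruent to $p$. These are mutually orthogonal diagonal projections.

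For large $m$ they lie in $\mf A_s$, where $s=R_m^2$. On legal patterns on $B_{3s}$ we then have $\sum_pb_p=1$ and $\tau_xb_p=b_{p+x}$. Take $\omega'$ from Lemma \ref{lem:soft}; it also has period $x$. As $m\to\infty$ the variances of the $b_p$ tend to $0$, and the sum of their expectations tends to $1$. So for each large $m$ there is a $p$ with $\omega'(b_p)>3/4$. Periodicity gives $\omega'(b_{p+x})>1/2$, which contradicts orthogonality.

\emph{Case (iii).} Let $m$ be least such that $\varrho_m>L_{K-1}$. Then stage $m$ is reached, and \eqref{eq:growth} gives $L_K\le C\varrho_m^{11/10}\le R_m^2=s$.

Sector $n$ has two level $K$ supertiles, and they have the same boundary colours. Let $\Pi\in\mf A_s$ be the projection onto the patterns in which the origin lies in one of them. Decoding gives $\Pi\ge P_{3s}$. On the range of $\Pi$, let $X$ exchange that supertile for the other one, and let $Z=\pm1$ record which is present. Extend both by zero. They are self-adjoint, with $X^2=Z^2=\Pi$ and $XZ=-ZX$.

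The exchange does not alter the set of mismatched edges. Nor does it alter the set of sites covered by level $n+1$ supertiles of sector $n$, since $K\ge n+1$ and supertiles are nested or disjoint. By Lemma \ref{lem:h}, $X$ commutes with $P_{3s}$. So does the diagonal operator $Z$.

Let $\omega$ be any ground state of $H$, with gap $\gamma$, and take $\omega'$ from Lemma \ref{lem:soft}. Anticommutation gives $\omega'(X)^2+\omega'(Z)^2\le1$. Hence
\[
\Var_{\omega'}(X)+\Var_{\omega'}(Z)\ge2\omega'(\Pi)-1\ge\tfrac12 .
\]
The lemma now yields
\[
\gamma\le4R_m^{-40}\le R_m^{-2}\le L_K^{-1}\le2^{-K}=2^{-n-T}.
\]
This completes the proof. \qed

\end{document}
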